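\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{conjecture*}{Conjecture}
\newtheorem*{definition*}{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\FF}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\TT}{\mathbb T}
\newcommand{\bV}{\mathbf V}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\cY}{\mathcal Y}
\renewcommand{\P}{\mathbb P}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\SP}{\mathtt{SP}}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\ord}{ord}

\begin{document}
\title[Sums and products of integers]{The Bombieri--Lang conjecture implies the sum-product conjecture over the integers}
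\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Erd\H{o}s and Szemer\'edi conjectured that any $n$ integers determine either $n^{2-o(1)}$ distinct sums or $n^{2-o(1)}$ distinct products. The best known exponents are slightly above $4/3$, and the analogous statement over the reals was recently disproved.

We prove the conjecture assuming the Bombieri--Lang conjecture on rational points, a hypothesis from which Alon, Angel, Benjamini and Lubetzky had obtained the exponent $15/14$. The result extends to every fixed number field, and to sums and products along any graph of positive density.

The proof has two parts. An unconditional entropy argument turns a counterexample into a linear equation with many solutions in a multiplicatively structured set. A construction of varieties of general type from product codes then excludes such equations. It also shows, under the same hypothesis, that the number of solutions of a unit equation over a fixed number field is subexponential in the rank.
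\end{abstract}

\maketitle

\section{Introduction}

\subsection{Sums and products}
For a finite subset $A$ of a ring, write $A+A$ and $A\times A$ for the sets of sums and of products of two elements of $A$. Erd\H{o}s and Szemer\'edi \cite{ES} proved that when $A\subset\Z$, one of these sets has size at least $|A|^{1+c}$ for an absolute constant $c>0$. Their \emph{sum-product conjecture} asserts that the exponent can be taken to be $2-o(1)$.

Elekes \cite{Elekes} reached the exponent $5/4$, and Solymosi \cite{Solymosi} reached $4/3-o(1)$. Konyagin and Shkredov \cite{KS} went beyond $4/3$, and the best value of which we are aware is $135/101-o(1)$, due to Zhang, Wang and Zeng \cite{ZWZ}. Stronger bounds are known under structural assumptions. For instance, following \cite{HRSZ,ABP}, the conjecture was proved in \cite{ZZW} for sets whose elements have few prime factors.

The general bounds above are valid over the reals, where the conjecture is false: Bloom, Sawin, Schildkraut and Zhelezov \cite{BSSZ} constructed counterexamples in number fields of growing degree. A proof over the integers therefore needs an arithmetic input that is unavailable in such fields. A candidate was brought into the subject by Alon, Angel, Benjamini and Lubetzky \cite{AABL}.

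\begin{conjecture*}[Bombieri--Lang]
If $X$ is a positive-dimensional variety of general type over a number field $F$, then $X(F)$ is not Zariski dense in $X$.
\end{conjecture*}

From this conjecture they derived the sum-product exponent $15/14$, which is smaller than the unconditional one. Our main result is that the same hypothesis gives the optimal exponent.

\begin{maintheorem}\label{thm-Z}
Assume the Bombieri--Lang conjecture. For every $\epsilon>0$, every sufficiently large finite set $A\subset\Z$ satisfies
\[ \max\{|A+A|\,,\,|A\times A|\}\geq |A|^{2-\epsilon}~. \]
\end{maintheorem}

The theorem is conditional, and we obtain no new unconditional exponent. It is reported in \cite{SerreBL} that on 7 December 2026 Alp\"oge announced a proof, obtained with a colleague, of Vojta's conjecture and hence of the Bombieri--Lang conjecture. We have not checked that work and do not use it. If it is confirmed, Theorems~\ref{thm-Z}--\ref{thm-units} hold unconditionally.

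\subsection{Sums and products along a dense graph}
Let $G$ be a graph and $F$ a field. Label the vertices of $G$ by distinct elements of $F$, and count the distinct sums and the distinct products of the two labels on an edge. As in \cite{AABL}, let $\SP_F(G)$ be the minimum, over all labelings, of the larger of these two counts. Theorem~\ref{thm-Z} follows from the case $G=K_n$, $F=\Q$ of the next result.

\begin{maintheorem}\label{thm-graph}
Assume the Bombieri--Lang conjecture. Fix a number field $F$ and $c,\epsilon>0$. If $n$ is sufficiently large, then every graph $G$ with $n$ vertices and at least $cn^2$ edges satisfies
\[ \SP_F(G)\geq n^{2-\epsilon}~. \]
\end{maintheorem}

By \cite{BSSZ}, the threshold for $n$ must depend on $F$. Some density assumption is also needed for a bound of the form $|E(G)|^{1-o(1)}$. Erd\H{o}s and Szemer\'edi conjectured such a bound for all graphs with $n^{1+\alpha}$ edges, and Alon, Ruzsa and Solymosi \cite{ARS} refuted it for each fixed $0<\alpha<1$. For general graphs, the Bombieri--Lang conjecture was known to give $|E(G)|^{3/5}$ up to a constant factor \cite{SS}.

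\subsection{Sum-products and unit equations}
A solution of
\begin{equation}\label{eq-unit}
y_1+\cdots+y_k=1
\end{equation}
is \emph{nondegenerate} if no nonempty subsum of the left side vanishes. Evertse, Schlickewei and Schmidt \cite{ESS} proved that a multiplicative group of rank $r\geq1$ in characteristic zero contains at most $\exp(C_kr)$ nondegenerate solutions. Over the reals, exponential growth in $r$ does occur for large $k$ \cite{BSSZ}. Over $\Q$ the truth is expected to be smaller (see \cite{EST,ESS}), and our method confirms this under the same hypothesis.

\begin{maintheorem}\label{thm-units}
Assume the Bombieri--Lang conjecture. Fix a number field $F$, an integer $k$ and $\epsilon>0$. If $r$ is sufficiently large, then every coset of every subgroup of $(F^*)^k$ of rank at most $r$ contains at most $e^{\epsilon r}$ nondegenerate solutions of \eqref{eq-unit}.
\end{maintheorem}

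Unit equations have been applied to sum-product problems before, e.g., in \cite{Chang,RZ,HRSZ,ABP}, for sets with strong multiplicative structure. Here we only know that $|A+A|$ and $|A\times A|$ are at most $|A|^{2-\kappa}$, with $\kappa$ arbitrarily small. We proceed as follows.

Call a set \emph{thin} if the entropy of a sum of $t$ independent random elements of it grows sublinearly in $t$. Having few sums yields a random step $a\mapsto a+x$ on $A$, with $x$ in an additively thin set. If the step has entropy $\alpha$ given $a$, then $H(x)$ is less than $2\alpha$. Likewise, having few products yields a step $a\mapsto\lambda a$ of entropy $\beta$, with $\lambda$ in a multiplicatively thin set and $H(\lambda)<2\beta$. We then alternate the two steps. We show that the resulting walk is essentially determined by its endpoints and the $x$'s, and also by its endpoints and the $\lambda$'s. So $H(x)$ and $H(\lambda)$ are both essentially at least $\alpha+\beta$, which is impossible. The only arithmetic input is a bound on the number of solutions of \eqref{eq-unit} in thin sets.

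We use the entropic sumset calculus (see \cite{Tao}) and an inequality of Kaimanovich and Vershik \cite{KV}. The extremal choice in Section~\ref{sec-dilates} is inspired by Petridis \cite{Petridis} and by Gowers, Green, Manners and Tao \cite{GGMT}, and \eqref{eq-fibring} is a form of the fibring inequality of the latter authors. The closest precedent for Section~\ref{sec-thin} is the structure theorem of Cohen and Zakharov \cite{CZ} for sets of moderate doubling over $\FF_2$. Obtaining uniformity from fibered powers goes back to Caporaso, Harris and Mazur \cite{CHM} (see also \cite{AV}), and our counting in an ultrapower uses Hrushovski's coarse dimension \cite{Hrushovski}.

\subsection{Organization}
Section~\ref{sec-thin} introduces thin sets and constructs the two steps. Section~\ref{sec-dilates} studies the intersections of a thin set with its dilates. In Section~\ref{sec-walk} we analyze the alternating walk, and reduce Theorem~\ref{thm-graph} to a statement on unit equations. Section~\ref{sec-BL} proves that statement together with Theorem~\ref{thm-units}, and is the only section that uses the Bombieri--Lang conjecture. Section~\ref{sec-end} lists some open problems.

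\section{Thin sets}\label{sec-thin}

In this section we show that a power saving in the number of sums is accounted for by differences from a thin set. We work in an arbitrary abelian group, written additively.

\subsection{Conventions}
Our proofs concern a sequence of putative counterexamples, indexed by $N\in\mathbb N$, with a size parameter $n=n_N\to\infty$. Fix a nonprincipal ultrafilter on $\mathbb N$. Limits and the symbols $o(1)$, $O(1)$ refer to this ultrafilter, and inequalities are asserted for almost all $N$ in its sense. Sets, random variables and group elements may depend on $N$, whereas \emph{constants} do not. A bound proved for every choice of an $N$-dependent parameter holds uniformly in that parameter, since we may take the worst choice for each $N$. We use this without further comment.

Logarithms and entropies are \emph{to base $n$}. In particular, the indicator of an event has entropy at most $\log2=o(1)$. All random variables have finite range, and a variable is \emph{tame} if it takes $n^{O(1)}$ values.

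We write $\P(Z\mid R)$ for the conditional probability of the observed value of $Z$. Let $a,C>0$ be constants. If $Z$ takes at most $n^C$ values and $H(Z\mid R)\geq a$, then
\begin{equation}\label{eq-diffuse}
\P\big(\,\P(Z\mid R)\leq n^{-a/2}\,\big)\geq \frac a{2C}-o(1)~.
\end{equation}
Indeed, outside this event $Z$ lies in a set of size at most $n^{a/2}$ determined by $R$.

\subsection{Null variables and thin sets}
For a group-valued $Y$, an arbitrary $T$, and a group-valued $U$ independent of $(Y,T)$, put
\[ \partial_U(Y\mid T)=H(Y+U\mid T)-H(U)=I(Y;Y+U\mid T)~. \]
We omit $T$ when it is trivial. By data processing, $\partial_{U+U'}(Y\mid T)\leq\partial_U(Y\mid T)$ for any further independent $U'$. Adding summands one at a time, we obtain the Kaimanovich--Vershik inequality: for independent pairs $(Y_i,T_i)$,
\begin{equation}\label{eq-KV}
H(Y_1+\cdots+Y_t\mid T_1,\ldots,T_t)\leq H(U)+\sum_{i=1}^t\partial_U(Y_i\mid T_i)~.
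\end{equation}

\begin{definition*}
For tame $Y$, the pair $(Y\mid T)$ is \emph{null} if for every constant $\epsilon>0$ there is a tame $U$ with $\partial_U(Y\mid T)\leq\epsilon$. A finite set $K$ is \emph{thin} if for every constant $\epsilon>0$ there is a tame $U$ such that $\partial_U(X)\leq\epsilon$ for all random variables $X$ with values in $K$.
\end{definition*}

For example, $\{1,\ldots,n\}\subset\Z$ and $\{0,1\}^{\lfloor\ln n\rfloor}\subset\Z^{\lfloor\ln n\rfloor}$ are thin: take $U$ uniform on a larger box.

\begin{lemma}\label{lem-closure}
A thin set has $n^{O(1)}$ elements. Subsets, translates and automorphic images of thin sets are thin. So are the union, the sum and the Cartesian product of two thin sets.
\end{lemma}

\begin{proof}
For $X$ uniform on $K$ we have $\log|K|\leq H(U)+\partial_U(X)$. The second assertion is immediate. For the third, let $U,U'$ be independent variables that serve for $K,K'$. Any coupling of $X\in K$ and $X'\in K'$ satisfies
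\[ I(X,X';X+U,X'+U')\leq\partial_U(X)+\partial_{U'}(X')~. \]
This settles the Cartesian product, and by data processing also the sum. For the union, use $U+U'$ and condition on whether the variable lies in $K$.
\end{proof}

\begin{lemma}\label{lem-null}
Let $Y$ be tame, and let $(Y_i,T_i)$ be independent copies of $(Y,T)$.
\begin{enumerate}[(a)]
\item The pair $(Y\mid T)$ is null if and only if for every constant $\epsilon>0$ there is a constant $C$ such that $H(Y_1+\cdots+Y_t\mid T_1,\ldots,T_t)\leq C+\epsilon t$ for each constant $t$.
\item If $(Y\mid T)$ is null, then $U$ in the definition can be taken to be a sum of a constant number of independent variables, each distributed as $Y$ conditioned on some value of $T$.
\item A null pair remains null after conditioning on an event that is determined by $(Y,T)$ and has probability bounded away from $0$.
\end{enumerate}
\end{lemma}

\begin{proof}
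Necessity in (a) is \eqref{eq-KV}. Conversely, if the bound in (a) holds, then for some constant $m$ the entropy increases by at most $2\epsilon$ from $t=m$ to $t=m+1$. This increment is the average of $\partial_U(Y\mid T)$ over the values of $T_1,\ldots,T_m$, where $U$ has the corresponding conditional law of $Y_1+\cdots+Y_m$. This proves (a) and (b). For an event $\cE$ as in (c) we have
\begin{equation}\label{eq-event}
\partial_U(Y\mid T)-\log2\leq\partial_U(Y\mid T,1_\cE)\leq\partial_U(Y\mid T)~.
\end{equation}
The middle term is the weighted average of the nonnegative quantities obtained by conditioning on $\cE$ and on its complement, so (c) follows.
\end{proof}

The next lemma says that whatever is lost in adding two independent variables is null.

\begin{lemma}\label{lem-sum}
If $(Y,W)$ and $(Y',W')$ are independent and $Y,Y'$ are tame, then $(Y\mid Y+Y',W,W')$ is null.
\end{lemma}

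\begin{proof}
Let $\rho$ be the infimum of $\lim\partial_U(Y\mid W)$ over all tame $U$, and define $\rho'$ similarly. Take $t$ independent copies of $(Y,W,Y',W')$. Let $P=\sum Y_i$ and $P'=\sum Y_i'$, and let $\mathbf W$ consist of all the $W_i$ and $W_i'$.

Build $P+P'$ one summand at a time. Conditioned on any value of its side information, each partial sum is tame and is independent of the next summand and its side information. Hence
\[ H(P+P'\mid\mathbf W)\geq t(\rho+\rho')-o(1)~. \]
On the other hand, by \eqref{eq-KV}, for each $\epsilon>0$ there is a constant $C$, independent of $t$, with
\[ H(P\mid\mathbf W)+H(P'\mid\mathbf W)\leq C+t(\rho+\rho'+\epsilon)~. \]
Since $P$ and $P'$ are independent given $\mathbf W$, subtraction gives $H(P\mid P+P',\mathbf W)\leq C+\epsilon t+o(1)$. Conditioning on all the sums $Y_i+Y'_i$ only lowers this entropy, and Lemma~\ref{lem-null}(a) applies.
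\end{proof}

\begin{lemma}\label{lem-thin}
Let $(Y\mid T)$ be null, let $\mu_\tau$ be the law of $Y$ given $T=\tau$, and let $\epsilon>0$ be a constant.
\begin{enumerate}[(a)]
\item There are a thin set $K$ and a variable $U$ with values in $K$ such that $\partial_U(Y\mid T)\leq\epsilon$.
\item There is a thin set $K'$ such that $\mu_T(Y+K')\geq n^{-\epsilon}$ with probability at least $1-\epsilon$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $0<\eta<1/2$ be a small constant. For each $j\geq1$ choose a tame $U_j$ with $\partial_{U_j}(Y\mid T)\leq\eta4^{-j}$. Let $\mathcal J$ be the set of $j$ for which this inequality holds at the index $N$, so that each constant $j$ belongs to $\mathcal J$ for almost all $N$.

For $y$ in the support of $\mu_\tau$, let $d_j(y,\tau)$ be the relative entropy of the law of $y+U_j$ with respect to the law of $Y+U_j$ given $T=\tau$. Then $\E\, d_j(Y,T)=\partial_{U_j}(Y\mid T)$. Define
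\[ S_\tau=\{y\in\operatorname{supp}\mu_\tau:\ d_j(y,\tau)\leq2^{-j}\text{ for all }j\in\mathcal J\}~. \]
By Markov's inequality, the event $\cE=\{Y\in S_T\}$ has probability at least $1-\eta$. The mutual information between the input and the output of a channel is at most the mean relative entropy of the output laws with respect to any fixed law. Therefore every $X$ with values in $S_\tau$ satisfies
\[ \partial_{U_j}(X)\leq\E\, d_j(X,\tau)\leq2^{-j}\qquad(j\in\mathcal J)~. \]
Thus $S_\tau$ is thin for every choice of $\tau$.

Apply Lemma~\ref{lem-null}(b),(c) to $(Y,T)$ conditioned on $\cE$. We get a variable $U$, with values in a thin set $K=S_{\tau_1}+\cdots+S_{\tau_m}$, for which $\partial_U(Y\mid T)\leq\eta$ under this conditioning. If $Y$ takes at most $n^C$ values, then \eqref{eq-event} gives $\partial_U(Y\mid T)\leq\eta+C\eta+o(1)$ without the conditioning. Take $\eta$ small enough.

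(b) Apply (a) with $\epsilon^2$, and let $K'=K-K$. Given $T$ and $Y+U$, the variable $Y$ is confined to $Y+U-K\subset Y+K'$. Hence
\[ \E[-\log\mu_T(Y+K')]\leq I(Y;Y+U\mid T)\leq\epsilon^2~, \]
and Markov's inequality completes the proof.
\end{proof}

\subsection{From few sums to a random step}

\begin{lemma}\label{lem-step}
Let $c,\kappa,\epsilon>0$ be constants and $|A|\leq n$. Let $(a,b)$ be uniform on a symmetric set $E\subset A^2$ with $|E|\geq cn^2$, and suppose that $a+b$ takes at most $n^{2-\kappa}$ values. Then there is a coupling of $a$ with a variable $a'$ of the same law such that:
\begin{enumerate}[(i)]
\item $a'-a$ takes values in a thin set;
\item $H(a'-a)\leq2H(a'\mid a)-\kappa+\epsilon$;
\item $\P(a'\in S(a))\leq\epsilon$ for every assignment of sets $S(a)$ of size at most $n^{\kappa/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $s=a+b$. The pair $(a,b)$ is obtained from two independent uniform elements of $A$ by conditioning on an event of probability at least $c$. So $(a\mid s)$ is null, by Lemmas~\ref{lem-sum} and~\ref{lem-null}(c). Let $\eta>0$ be a small constant, and choose $U$ with values in a thin set $K$ such that $\partial_U(a\mid s)\leq\eta$. With independent copies $U_1,U_2$ of $U$, let
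\[ T=(s,\ a+U_1,\ b+U_2)~. \]
By the symmetry of $E$, we have $I(a;T\mid s)\leq2\eta$.

Sample $a'$ from the law of $a$ given $T$, independently of everything else given $T$, and set $b'=s-a'$. Both $a$ and $a'$ lie in $a+U_1-K$, which proves (i).

By symmetry, $(b,b')$ has the law of $(a,a')$. Moreover $H(a,b)=2-o(1)$, and
\[ H(a'\mid a,b)\geq H(a'\mid T)\geq H(a\mid s)-2\eta\geq\kappa-2\eta-o(1)~. \]
The difference $a'-a=b-b'$ is a function of $(a,a')$ and also of $(b,b')$. Submodularity therefore gives
\begin{align*}
H(a'-a)&\leq H(a,a')+H(b,b')-H(a,b,a',b')\\
&\leq2+2H(a'\mid a)-(2+\kappa-2\eta)+o(1)~,
\end{align*}
which yields (ii).

For (iii), compare the law of $(s,a,a')$ with the law under which $a$ and $a'$ are independent given $s$. The relative entropy is $I(a;a'\mid s)\leq2\eta$. Let $r(s)$ be the number of pairs in $E$ with sum $s$. Under the second law, the event $a'\in S(a)$ has probability at most
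\[ n^{\kappa/2}\,\E[1/r(s)]\leq n^{\kappa/2}\,n^{2-\kappa}/|E|\leq n^{-\kappa/2+o(1)}~. \]
By data processing, its probability under the first law is at most $4\eta/\kappa+o(1)$.
\end{proof}

\section{Dilates of a thin set}\label{sec-dilates}

Let $F$ be a field. A subset of $F$ is \emph{additively thin} if it is thin in $(F,+)$, and a subset of $F^*$ is \emph{multiplicatively thin} if it is thin in $(F^*,\times)$. In this section and the next we assume that $F$ has the following property, which is proved for number fields in Section~\ref{sec-BL}.

\medskip\noindent
\textbf{Property (U).} \emph{For every constant $k$, a thin subset of the group $(F^*)^k$ contains at most $n^{o(1)}$ nondegenerate solutions of \eqref{eq-unit}.}
\medskip

\begin{lemma}\label{lem-meet}
If $K$ is additively thin and $\Lambda$ is multiplicatively thin, then $|K\cap\Lambda|\leq n^{o(1)}$.
\end{lemma}

\begin{proof}
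Suppose that $|K\cap\Lambda|\geq n^c$ for a constant $c>0$, and let $X_1,\ldots,X_k$ be independent and uniform on $K\cap\Lambda$. By \eqref{eq-KV}, their sum $s$ has entropy at most $C+ck/2$, with $C$ independent of $k$. With probability $1-o(1)$ no nonempty subsum vanishes. In that case $(X_i/s)_i$ is a nondegenerate solution of \eqref{eq-unit} in the Cartesian power $(s^{-1}\Lambda)^k$. By (U), we have $H(X_1,\ldots,X_k\mid s)=o(1)$. Hence $ck\leq C+ck/2+o(1)$, which fails for large $k$.
\end{proof}

The goal of this section is the following stronger statement.

\begin{proposition}\label{prop-dilates}
Let $K$ be additively thin, $\Lambda$ multiplicatively thin, and $\delta>0$ a constant. Then at most $n^{o(1)}$ elements $h\in\Lambda$ satisfy $|K\cap hK|\geq n^\delta$.
\end{proposition}

The idea is to pass from single elements $h$ to long products of them. Such products have many representations, and this leads back to Lemma~\ref{lem-meet}.

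\subsection{Two entropy inequalities}
A \emph{system} is a pair $\bV=(V\mid W)$ with $V$ tame and $F$-valued. Its entropy is $H(\bV)=H(V\mid W)$. For $h\in F^*$ and independent copies $(V_0,W_0)$, $(V_1,W_1)$, define the systems
\[ \bV_h^+=(V_0-hV_1\mid W_0,W_1)~,\qquad \bV_h^-=(V_0\mid V_0-hV_1,W_0,W_1)~. \]
Put
\[ D_h(\bV)=H(\bV_h^-)=2H(\bV)-H(\bV_h^+)~. \]
Note that $0\leq D_h(\bV)\leq H(\bV)$ and $D_{1/h}(\bV)=D_h(\bV)$.

\begin{lemma}
For every system $\bV$ and all $g,h\in F^*$,
\begin{align}
D_h(\bV_g^+)+D_h(\bV_g^-)&\geq2D_h(\bV)~,\label{eq-fibring}\\
D_h(\bV_g^-)&\leq D_{gh}(\bV)~.\label{eq-compose}
\end{align}
\end{lemma}

\begin{proof}
Take independent copies $(V_{ij},W_{ij})$ for $i,j\in\{0,1\}$, and condition on all the $W_{ij}$ throughout. Let
\[ S_i=V_{i0}-gV_{i1}~,\qquad T_j=V_{0j}-hV_{1j}~,\qquad Q=S_0-hS_1=T_0-gT_1~. \]
Then
\begin{align*}
H\big((\bV_g^+)_h^+\big)+H\big((\bV_g^-)_h^+\big)&=H(Q)+H(T_0\mid S_0,S_1)\\
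&\leq H(Q,T_0)=H(T_0,T_1)=2H(\bV_h^+)~.
\end{align*}
Subtracting this from $2H(\bV_g^+)+2H(\bV_g^-)=4H(\bV)$ gives \eqref{eq-fibring}. Next, $D_h(\bV_g^-)=H(V_{00}\mid T_0,S_0,S_1)$. Since $T_0+hS_1=V_{00}-ghV_{11}$, this is at most $D_{gh}(\bV)$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop-dilates}}
Suppose that there are at least $n^\beta$ such elements $h$, for a constant $\beta>0$. Replace $\Lambda$ by the set of these elements and their inverses. It is still thin, and $|K\cap hK|\geq n^\delta$ for all $h\in\Lambda$. Call a probability measure $\nu$ on $\Lambda$ \emph{admissible} if all its atoms are at most $n^{-\beta+o(1)}$.

\smallskip\noindent
\emph{Step 1: an extremal ratio.}
Let $p$ be the supremum of
\[ \lim\ \E_{h\sim\nu}D_h(\bV)\,/\,H(\bV) \]
over all admissible $\nu$ and all systems $\bV$ with $\lim H(\bV)>0$. Clearly $p\leq1$. We claim that $p>0$.

Choose a tame $U$ with $\partial_U(X)\leq\delta/4$ for all $X$ with values in $K$, and let $U_0,U_1$ be independent copies of it. Given $h\in\Lambda$, let $X$ be uniform on $K\cap hK$, and set $Y_0=U_0+X$ and $Y_1=U_1+X/h$. Then $Y_0-hY_1=U_0-hU_1$, so
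\begin{align*}
2H(U)+\delta/2\geq H(Y_0,Y_1)&\geq H(U_0-hU_1)+H(Y_0,Y_1\mid U_0,U_1)\\
&\geq H(U_0-hU_1)+\delta~.
\end{align*}
Thus $D_h(U)\geq\delta/2$ for all $h\in\Lambda$, and the claim follows.

For every system $\bV$ and every admissible $\nu$, the positive part of $D_h(\bV)-pH(\bV)$ has mean $o(1)$. Otherwise it would exceed a positive constant on an event of probability bounded away from $0$. Conditioning $\nu$ on that event would give an admissible measure with ratio greater than $p$. Writing $\Delta(\bV)=pH(\bV)-\E_{h\sim\nu}D_h(\bV)$, we conclude that
\begin{equation}\label{eq-defect}
\E_{h\sim\nu}\big|D_h(\bV)-pH(\bV)\big|=\Delta(\bV)+o(1)~.
\end{equation}
In particular $\Delta\geq-o(1)$. By \eqref{eq-fibring} we have $\Delta(\bV_g^+)+\Delta(\bV_g^-)\leq2\Delta(\bV)$, and so
\begin{equation}\label{eq-double}
\Delta(\bV_g^-)\leq2\Delta(\bV)+o(1)\qquad\text{for all }g\in F^*~.
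\end{equation}

\smallskip\noindent
\emph{Step 2: products with many representations.}
Let $\nu$ be admissible and invariant under inversion, and let $f(L)$ be the entropy of a product of $L$ independent samples from $\nu$. Then $f(1)\geq\beta-o(1)$. By \eqref{eq-KV}, $f(L)\leq C+\beta L/4$, where $C$ does not depend on $\nu$. If $f(2L)>2f(L)-\beta/2$ held for $L=1,2,\ldots,2^{j-1}$, we would get $f(2^j)\geq2^j\beta/2-o(1)$, which is false for large $j$. So there is a constant $L_0$, independent of $\nu$, such that
\[ 2f(L)-f(2L)\geq\beta/2\qquad\text{for some constant }L\leq L_0~. \]
Let $g,g'$ be independent products of $L$ samples each, and let $q=g'/g$. Then $q$ is a product of $2L$ independent samples $h_1,\ldots,h_{2L}$ from $\nu$, and $H(g\mid q)=2f(L)-f(2L)\geq\beta/2$. As $g$ takes at most $|\Lambda|^{L_0}$ values, \eqref{eq-diffuse} gives a constant $\theta>0$, independent of $\nu$, for which
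\begin{equation}\label{eq-A}
\P(\cA)\geq2\theta~,\qquad\text{where }\ \cA=\{\P(g\mid q)\leq n^{-\beta/4}\}~.
\end{equation}

\smallskip\noindent
\emph{Step 3: passing to products.}
Let $\zeta>0$ be a constant, small in terms of $p,L_0,\theta$. Choose an admissible $\nu$ and a system $\bV=(V\mid W)$ with $\lim H(\bV)>0$ and $\Delta(\bV)\leq\zeta H(\bV)$. Since $D_h=D_{1/h}$, we may average $\nu$ with its image under inversion. So Step 2 applies to $\nu$.

Set $\bV_0=\bV$ and $\bV_j=(\bV_{j-1})^-_{h_j}$, so that $H(\bV_j)=D_{h_j}(\bV_{j-1})$. By \eqref{eq-defect} and \eqref{eq-double},
\[ \E\big|H(\bV_j)-pH(\bV_{j-1})\big|\leq2^{j-1}\zeta H(\bV)+o(1)~, \]
where the expectation is over $h_1,\ldots,h_j$. Summing over $j$,
\[ \E\big|H(\bV_{2L})-p^{2L}H(\bV)\big|\leq4^{L}\zeta H(\bV)+o(1)~. \]
Repeated use of \eqref{eq-compose} gives $H(\bV_{2L})\leq D_q(\bV)$. Put $\xi=\frac12p^{2L_0}\lim H(\bV)>0$. If $\zeta$ is small enough, Markov's inequality yields
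\begin{equation}\label{eq-Dq}
\P\big(D_q(\bV)\geq\xi\big)\geq1-\theta~.
\end{equation}

\smallskip\noindent
\emph{Step 4: a common dilate.}
Let $(V,W)$ and $(V',W')$ be independent copies, independent also of $(g,g')$. Put
\[ R=(q,\ V-qV',\ W,\ W')~,\qquad \cB=\{\P(V\mid R)\leq n^{-\xi/2}\}~. \]
For each value of $q$, the entropy of $V$ given $R$ is $D_q(\bV)$. By \eqref{eq-diffuse}, conditioned on any $(g,g')$ with $D_q(\bV)\geq\xi$, the event $\cB$ has probability at least a positive constant. Together with \eqref{eq-A} and \eqref{eq-Dq}, this gives $\P(\cA\cap\cB)\geq2\theta'$ for a constant $\theta'>0$.

Apply Lemma~\ref{lem-sum} to the independent variables $gV$ and $-g'V'$, with side information $(g,W)$ and $(g',W')$. The tuple $(gV-g'V',g,g',W,W')$ carries the same information as $(R,g)$, so $(gV\mid R,g)$ is null. Moreover, given $R$, the variables $g$ and $V$ are independent, and $g$ has the law $\P(\,\cdot\mid q)$. Let $\tilde V$ be a further independent sample from the law of $V$ given $R$.

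Fix a constant $0<\epsilon<\min\{\theta',\xi/4,\beta/8\}$. Lemma~\ref{lem-thin}(b) provides an additively thin set $K'$ such that, with probability at least $1-\epsilon$,
\begin{equation}\label{eq-C}
\P\big(g(\tilde V-V)\in K'\ \big|\ R,g,V\big)\geq n^{-\epsilon}~.
\end{equation}
Fix values of $R$ and $V$ given which $\cA$, $\cB$ and \eqref{eq-C} hold together with probability at least $\theta'$. Let $\Lambda'$ be the set of values of $g$ for which they do.

By $\cA$ we have $|\Lambda'|\geq\theta'n^{\beta/4}$. By $\cB$ we have $\P(\tilde V=V)\leq n^{-\xi/2}\leq\frac12n^{-\epsilon}$. So for each $g\in\Lambda'$, with probability at least $\frac12n^{-\epsilon}$, the element $x=\tilde V-V$ is nonzero and $gx\in K'$. The law of $x$ does not depend on $g$. Hence some $x\neq0$ satisfies
\[ |\Lambda'\cap x^{-1}K'|\geq\tfrac12n^{-\epsilon}|\Lambda'|\geq n^{\beta/8}~. \]
But $\Lambda'$ consists of products of $L$ elements of $\Lambda$, so it is multiplicatively thin, while $x^{-1}K'$ is additively thin. This contradicts Lemma~\ref{lem-meet}. \qed

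\section{The alternating walk}\label{sec-walk}

We now complete the combinatorial part of the proof. It is unconditional and valid in any field.

\begin{theorem}\label{thm-reduction}
Suppose that the field $F$ has Property \emph{(U)} for every sequence $n\to\infty$. Then for all $c,\kappa>0$ and all sufficiently large $n$, every graph $G$ with $n$ vertices and at least $cn^2$ edges has $\SP_F(G)>n^{2-\kappa}$.
\end{theorem}

\begin{proof}
Take a sequence of counterexamples, and delete the vertex labeled $0$ if there is one. Let $(a,b)$ be the labels of a uniformly random ordered edge. Set
\[ \ell=\lceil2/\kappa\rceil~,\qquad \epsilon=1/(4\ell^2)~. \]
Apply Lemma~\ref{lem-step} in $(F,+)$ and in $(F^*,\times)$. We obtain two Markov kernels, both preserving the law of $a$. The first is a step $a\mapsto a+x$, with $x$ in an additively thin set $K$. The second is a step $a\mapsto\lambda a$, with $\lambda$ in a multiplicatively thin set $\Lambda$. Writing $\alpha=H(x\mid a)$ and $\beta=H(\lambda\mid a)$, part (ii) of the lemma gives
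\begin{equation}\label{eq-upper}
H(x)+H(\lambda)\leq2(\alpha+\beta)-2\kappa+2\epsilon~.
\end{equation}

Starting from $a_0$ with the law of $a$, alternate the two kernels:
\[ c_i=a_{i-1}+x_i~,\qquad a_i=\lambda_ic_i\qquad(i=1,\ldots,\ell)~. \]
Let $\Pi$ be the resulting path. Given $a_0$, it takes at most $n^{2\ell}$ values and has entropy $\ell(\alpha+\beta)$. With $\gamma_0=1$ and $\gamma_i=(\lambda_1\cdots\lambda_i)^{-1}$, we have
\begin{equation}\label{eq-path}
\gamma_ia_i=a_0+\gamma_0x_1+\cdots+\gamma_{i-1}x_i~.
\end{equation}
Part (iii) of the lemma and the Markov property give the following \emph{avoidance bound}: any one step lands in a set of size at most $n^{\kappa/2}$, chosen as a function of the preceding path, with probability at most $\epsilon$.

\smallskip\noindent
\emph{Recovering the path from the additive steps.}
Put $t_1=c_1\neq0$ and $t_i=\gamma_{i-1}x_i$ for $2\leq i\leq\ell$. A vanishing subsum of the $t_i$ with largest index $i$ confines $c_i$ to a set of at most $2^\ell$ values determined by the preceding path. By the avoidance bound, with probability at least $1-\ell\epsilon$ no nonempty subsum vanishes.

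On this event, \eqref{eq-path} shows that $\big(t_i/(\gamma_\ell a_\ell)\big)_i$ is a nondegenerate solution of \eqref{eq-unit} with $k=\ell$. Once $a_0,a_\ell,x_1,\ldots,x_\ell$ are given, its $i$-th coordinate is a known nonzero multiple of $\lambda_i\cdots\lambda_\ell$. So the solution lies in a known thin set, and it determines $\Pi$. By (U), only $n^{o(1)}$ paths remain. Accounting for $a_\ell$, the $x_i$ and the complementary event, we get
\begin{equation}\label{eq-lower-x}
\ell(\alpha+\beta)\leq1+\ell H(x)+2\ell^2\epsilon+o(1)~.
\end{equation}

\smallskip\noindent
\emph{Recovering the path from the multiplicative steps.}
Let $z_i=\gamma_ia_i-a_0$. By \eqref{eq-path}, $z_i$ lies in $K_i=\gamma_0K+\cdots+\gamma_{i-1}K$. The set
\[ K_i'=(K-K)\ \cup\ \gamma_{i-1}^{-1}(K_i-K_i) \]
depends only on $\lambda_1,\ldots,\lambda_{i-1}$, and is additively thin for any choice of them. By Proposition~\ref{prop-dilates}, only $n^{o(1)}$ values of $\lambda_i\in\Lambda$ satisfy $|K_i'\cap\lambda_iK_i'|\geq n^\epsilon$. By the avoidance bound, with probability at least $1-\ell\epsilon$ we have
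\[ |K_i'\cap\lambda_iK_i'|<n^\epsilon\qquad\text{for all }1\leq i<\ell~. \]

Suppose that this holds and that $a_0,a_\ell,\lambda_1,\ldots,\lambda_\ell$ are given. Then $z_\ell$ is known. Consider two solutions $(z_i,x_{i+1})\in K_i\times K$ of
\[ z_{i+1}=z_i+\gamma_{i-1}\lambda_i^{-1}x_{i+1} \]
with the same $z_{i+1}$. Their second coordinates differ by an element of $K_i'\cap\lambda_iK_i'$. So $z_{i+1}$ leaves at most $n^\epsilon$ possibilities for $(z_i,x_{i+1})$. Working backwards to $z_1=x_1$, at most $n^{\ell\epsilon}$ paths remain. Therefore
\begin{equation}\label{eq-lower-lambda}
\ell(\alpha+\beta)\leq1+\ell H(\lambda)+\ell\epsilon+2\ell^2\epsilon+o(1)~.
\end{equation}

\smallskip
Adding \eqref{eq-lower-x} and \eqref{eq-lower-lambda} and substituting \eqref{eq-upper}, we obtain
\[ 4\leq2\ell\kappa\leq2+7\ell^2\epsilon+o(1)=\tfrac{15}4+o(1)~, \]
a contradiction.
\end{proof}

\section{Unit equations and varieties of general type}\label{sec-BL}

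Throughout this section $F$ is a fixed number field, $k$ is a constant, $\TT$ is the torus $\mathbb G_m^k$, and the Bombieri--Lang conjecture is assumed. We prove the following.

\begin{proposition}\label{prop-BL}
Let $\Sigma\subset\TT(F)$ be a set of $n^{O(1)}$ nondegenerate solutions of \eqref{eq-unit}. Suppose that for all constants $d\geq1$ and $\epsilon>0$ there is a constant $m\geq2$ with the following property: the product of any $m$ independent random elements of $\Sigma$, taken modulo $d$-th powers in $\TT(F)$, has entropy at most $\epsilon m$. Then $|\Sigma|\leq n^{o(1)}$.
\end{proposition}

\begin{proof}[Proof of Theorems~\ref{thm-Z}, \ref{thm-graph} and~\ref{thm-units}]
By \eqref{eq-KV}, the solutions lying in a thin set satisfy the hypothesis of Proposition~\ref{prop-BL}. So $F$ has Property (U), and Theorem~\ref{thm-reduction} gives Theorem~\ref{thm-graph}, hence also Theorem~\ref{thm-Z}.

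If Theorem~\ref{thm-units} fails along a sequence $r\to\infty$, put $n=\lceil e^r\rceil$, and let $\Sigma$ consist of $\lceil e^{\epsilon r}\rceil$ solutions from the offending coset. A subgroup of $\TT(F)$ of rank at most $r$ has at most $d^{r+k}=n^{O(1)}$ classes modulo $d$-th powers. The hypothesis of the proposition thus holds for large $m$, a contradiction.
\end{proof}

\subsection{Passing to the ultrapower}
Let $\FF$ be the ultrapower of $F$. We identify a sequence $S$ of finite subsets of $F^s$ with its ultraproduct in $\FF^s$, and put
\[ \ex(S)=\lim\log\max\{|S|,1\}~. \]
The intersection of such a set with a subvariety defined over $\FF$, or with its complement, is again a set of this kind. The exponent $\ex$ of a finite union is the maximum of the exponents. If all fibers of a coordinate projection $\pi$ on $S$ have exponent at most $a$, then $\ex(S)\leq\ex(\pi(S))+a$.

We need two results from algebraic geometry.

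\begin{theorem}[Abramovich \cite{Abramovich}]\label{thm-Ab}
Let $\cY\to B$ be a smooth projective family of positive-dimensional complex varieties of general type, with $B$ irreducible. Then some fibered power $\cY^s_B$ admits a dominant rational map to a positive-dimensional variety of general type.
\end{theorem}

\begin{theorem}[Iitaka \cite{Iitaka}; see also \cite{Noguchi,Vojta}]\label{thm-Ii}
Let $Z$ be an irreducible closed subvariety of a torus over an algebraically closed field of characteristic zero, with finite stabilizer under translation. Then $Z$ is of logarithmic general type. That is, if $Z^\circ\to Z$ is a resolution and $Z^\circ=\bar Z\setminus D$, with $\bar Z$ smooth projective and $D$ a simple normal crossings divisor, then $K_{\bar Z}+D$ is big.
\end{theorem}

\begin{lemma}\label{lem-ultra}
If $Y$ is a geometrically irreducible variety of general type over $\FF$ and $\dim Y>0$, then $Y(\FF)$ is not Zariski dense in $Y$.
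\end{lemma}

\begin{proof}
We may assume that $Y$ is smooth and projective. It is defined over a finitely generated subfield $F(B)\subset\FF$. The variety $B$ is geometrically irreducible, since $F$ is algebraically closed in $\FF$. After shrinking $B$, spread $Y$ out to a smooth projective family $\cY\to B$ of varieties of general type. Then $Y$ is the fiber over a point $b\in B(\FF)$ that is generic over $F$.

By specialization, the map in Theorem~\ref{thm-Ab} and its target may be taken to be defined over a number field. The Bombieri--Lang conjecture then places $\cY_B^s(F)$ in a proper closed subset $X\subset\cY_B^s$ defined over $F$. By \L o\'s's theorem, $X$ also contains $\cY_B^s(\FF)$. Since $b$ is generic, $X_b$ is a proper closed subset of $Y^s$, and it contains $Y(\FF)^s$.
\end{proof}

\subsection{A variety built from a product code}
Suppose that Proposition~\ref{prop-BL} fails, so that $\ex(\Sigma)>0$. Among the irreducible closed subvarieties $Z\subset\TT$ over $\FF$ with $\ex(\Sigma\cap Z)>0$, choose one of least dimension. Replace $\Sigma$ by $\Sigma\cap Z$, and put $\sigma=\ex(\Sigma)>0$. Then $\dim Z>0$, and
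\begin{equation}\label{eq-general}
\ex(\Sigma\cap Z')=0\qquad\text{for every proper closed subset $Z'\subset Z$ over $\FF$}~.
\end{equation}
In particular $\Sigma$ is dense in $Z$. Hence $Z$ is geometrically irreducible and lies in the hyperplane \eqref{eq-unit}.

The stabilizer of $Z$ is finite. Otherwise it contains a nontrivial one-parameter subgroup $u\mapsto(u^{e_1},\ldots,u^{e_k})$, and each $y\in\Sigma$ satisfies $\sum_jy_ju^{e_j}=1$ identically in $u$. The coefficient of a nonzero power $u^{e_j}$ is then a vanishing subsum, contrary to nondegeneracy.

Take $\bar Z$ and $D$ as in Theorem~\ref{thm-Ii}, over the algebraic closure of $\FF$. Let $E$ be the sum of the divisors of zeros and the divisors of poles of the $k$ coordinate functions on $\bar Z$. As $K_{\bar Z}+D$ is big, there are an integer $q\geq1$ and a section
\[ 0\neq\eta\in H^0\big(\bar Z,\ q(K_{\bar Z}+D)-E\big)~. \]
Set $d=4q$ and $\epsilon=\sigma/(4d)$, and take the corresponding $m$ from the hypothesis of the proposition. Let $t=m^d$, and let $\mathcal L$ be the set of the $dm^{d-1}$ axis-parallel lines of the grid $[m]^d$.

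Assign independent uniform elements $y_i\in\Sigma$ to the points $i\in[m]^d$. The classes of the line products $\prod_{i\in\ell}y_i$ modulo $d$-th powers have joint entropy at most $dm^{d-1}\epsilon m=\sigma t/4$. So some list of classes, represented by elements $c_\ell\in\TT(F)$, has probability at least $n^{-\sigma t/4}$. Define
\[ \cW=\Big\{(y,u)\in Z^{[m]^d}\times\TT^{\mathcal L}:\ \prod_{i\in\ell}y_i=c_\ell\, u_\ell^{\,d}\ \text{ for all }\ell\in\mathcal L\Big\}~, \]
which is finite over $Z^{[m]^d}$. Let $\cS$ be the set of $F$-rational solutions $(y,u)$ with all $y_i\in\Sigma$. By the choice of the $c_\ell$,
\begin{equation}\label{eq-many}
\ex(\cS)\geq3\sigma t/4~.
\end{equation}

For an irreducible closed $Y\subset\cW$, let $J(Y)$ be the set of $i$ for which the image of $y_i\colon Y\to Z$ has positive dimension. Call $I\subset J(Y)$ \emph{free} if the projection $y_I\colon Y\to Z^I$ is dominant. Subsets of free sets are free.

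\begin{lemma}\label{lem-gt}
Let $Y\subset\cW$ be closed and geometrically irreducible, with $\dim Y>0$. Suppose that for every nonempty $\Phi\subset J(Y)$, every inclusion-maximal free subset of $\Phi$ has more than $|\Phi|/2$ elements. Then $Y$ is of general type.
\end{lemma}

\begin{proof}
Write $J=J(Y)$. Given nonnegative weights on $J$, list $J$ by decreasing weight and build a free set greedily. This set meets each initial segment of the list in a maximal free subset of that segment. It therefore contains at least half of each initial segment, and carries at least half of the total weight. By linear programming duality, there are free sets $I_1,\ldots,I_M$, with repetitions allowed and $M\geq4$, such that each $i\in J$ lies in at least $M/2$ of them.

Work over the algebraic closure of $\FF$. The singletons in $J$ are free. Choose a smooth projective model $\bar Y$ on which the dominant maps $y_i$, $i\in J$, extend to morphisms $\bar Y\to\bar Z$. Denote the coordinates of $y_i$ by $y_{ij}$. For a prime divisor $P\subset\bar Y$, put
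\[ w_{ij}=\ord_Py_{ij}~,\qquad \|w\|=\sum_{i,j}|w_{ij}|~. \]
Note that $w_{ij}=0$ for $i\notin J$. We claim that
\begin{equation}\label{eq-distance}
w\neq0\quad\Longrightarrow\quad\|w\|\geq d=4q~.
\end{equation}
Indeed, fix $j$ such that the array $(w_{ij})_i$ is nonzero. The equations of $\cW$ show that all its line sums are divisible by $d$. If some line sum is nonzero, we are done. Otherwise, a nonzero $d$-dimensional array with vanishing line sums has at least $2^d$ nonzero entries, by induction on the dimension.

Next we construct pluricanonical forms. The function field of $Y$ is algebraic over the field generated by the $y_{ij}$. So for a free set $I$ we can choose a wedge $\tau_I$ of forms $dy_{ij}/y_{ij}$ that completes the pullback of a nonzero top form on $Z^I$ to a nonzero top form on $Y$. Writing $\eta=f_i\,\omega_i^{\otimes q}$ with $\omega_i$ a rational top form on $Z$, define
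\[ \Theta_I=\prod_{i\in I}y_i^*f_i\cdot\Big(\bigwedge_{i\in I}y_i^*\omega_i\wedge\tau_I\Big)^{\otimes q}~. \]
This is a nonzero rational $q$-canonical form on $\bar Y$, and it does not depend on the choice of the $\omega_i$.

To bound its order along $P$, take $\omega_i$ to be the standard local generator of $K_{\bar Z}+D$ at the image under $y_i$ of the generic point of $P$. Then $f_i$ is a local section of $\mathcal O(-E)$, so $\ord_Py_i^*f_i\geq\sum_j|w_{ij}|$. The top form in parentheses is a wedge of regular and logarithmic differentials, so it has at most a simple pole along $P$. If $w=0$, it has no pole: in that case $\tau_I$ is regular along $P$, and since $Z^\circ\to\TT$ is proper, each $y_i$ maps the generic point of $P$ into $Z^\circ$. Thus $\ord_P\Theta_I\geq0$ when $w=0$, and in all cases
\[ \ord_P\Theta_I\geq-q+\sum_{i\in I}\sum_j|w_{ij}|~. \]

Let $\Theta=\Theta_{I_1}\cdots\Theta_{I_M}$. When $w\neq0$, \eqref{eq-distance} gives
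\[ \ord_P\Theta\geq-qM+\tfrac M2\|w\|\geq\tfrac M4\|w\|\geq\|w\|~. \]
So $\ord_P\Theta\geq\|w\|$ for every $P$. Hence $\Theta$ and all the forms $y_{ij}\Theta$ are regular sections of $qMK_{\bar Y}$. They define a generically finite map, and so $K_{\bar Y}$ is big.
\end{proof}

\subsection{Counting points: proof of Proposition~\ref{prop-BL}}
We claim that every irreducible closed $Y\subset\cW$ over $\FF$ satisfies
\begin{equation}\label{eq-few}
\ex(\cS\cap Y)\leq\sigma|J(Y)|/2~.
\end{equation}
Applied to the components of $\cW$, this gives $\ex(\cS)\leq\sigma t/2$. That contradicts \eqref{eq-many} and proves the proposition.

We prove \eqref{eq-few} by induction on $\dim Y$, the case $\dim Y=0$ being trivial. Passing to a subvariety can only shrink $J$. So by induction, every proper closed subset of $Y$ obeys the bound in \eqref{eq-few}. We may therefore assume that $Y(\FF)$ is dense in $Y$, and then $Y$ is geometrically irreducible. By Lemma~\ref{lem-ultra}, $Y$ is not of general type. By Lemma~\ref{lem-gt}, there are a nonempty $\Phi\subset J(Y)$ and a maximal free subset $I\subset\Phi$ with $|I|\leq|\Phi|/2$.

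For each $i\in\Phi\setminus I$, the set $I\cup\{i\}$ is not free. So some nonzero regular function $\varphi_i$ on $Z^I\times Z$ satisfies $\varphi_i(y_I,y_i)=0$ on $Y$. Choose $z_i\in Z(\FF)$ such that $\varphi_i(\,\cdot\,,z_i)$ is not identically zero. Let $Y'\subset Y$ be the locus where $\varphi_i(y_I,z_i)=0$ for some $i\in\Phi\setminus I$. As $I$ is free, $Y'$ is a proper closed subset of $Y$, and it is covered by the induction hypothesis.

On $Y\setminus Y'$, the value of $y_I$ confines each $y_i$, $i\in\Phi\setminus I$, to a proper closed subset of $Z$. By \eqref{eq-general}, the set of values of $y_\Phi$ on $\cS\cap(Y\setminus Y')$ has exponent at most
\[ \sigma|I|\leq\sigma|\Phi|/2~. \]
Each fiber of $y_\Phi$ is a proper closed subset of $Y$, on which the $y_i$ with $i\in\Phi$ are constant. By induction, it meets $\cS$ in a set of exponent at most $\sigma(|J(Y)|-|\Phi|)/2$. Adding the two bounds gives \eqref{eq-few}. \qed

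\section{Concluding remarks and open problems}\label{sec-end}

By Theorem~\ref{thm-reduction}, a failure of the sum-product conjecture in any field produces a thin set with polynomially many nondegenerate solutions of a unit equation. To obtain Theorem~\ref{thm-Z} without the Bombieri--Lang conjecture, it would thus suffice to prove Property (U) for $\Q$ directly. Our argument gives no rate for the $o(1)$ term in the exponent, and it would be interesting to find one.

The positive density in Theorem~\ref{thm-graph} is used in Lemma~\ref{lem-step}, where nullity has to survive conditioning on the edge set. We do not know whether $n^{2-o(1)}$ edges suffice. The examples of \cite{ARS} are consistent with this.

Finally, Erd\H{o}s also conjectured that for each $k$, any $n$ integers determine $n^{k-o(1)}$ sums or products of $k$ terms. The factor $2$ in Lemma~\ref{lem-step}(ii) is essential to our proof, and we have no substitute for it when $k\geq3$. Whether that conjecture also follows from the Bombieri--Lang conjecture is left open.

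\end{document}
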